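\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Ical{\mathcal{I}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\bd{\mathbf{d}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}

\title{Set-theoretic complete intersections in Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

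\begin{document}

\begin{abstract}
We prove that every closed complex submanifold of $\C^n$ of pure dimension $k\le \frac23 n-1$ is the common zero set of $n-k$ entire functions. Nothing is assumed about its normal bundle. The same holds for local complete intersections in any Stein manifold of dimension $n$, provided that the dual cohomology class is torsion.
\end{abstract}

\keywords{Stein manifold, set-theoretic complete intersection, normal bundle, Oka manifold}
\subjclass[2020]{32C25, 32E10, 32Q56, 14M10}

\maketitle

\section{Introduction}

This paper is concerned with the number of holomorphic equations needed to cut out a subvariety of a Stein manifold. A closed complex subspace $A$ of pure codimension $q$ in a complex manifold $X$ is a \emph{set-theoretic complete intersection} if its underlying set is the zero fibre of a holomorphic map $X\to\C^q$. Accounts of the subject can be found in \cite{Forster,Schneider} and \cite[\S 8.5]{Fbook}. It is an old question whether every closed submanifold of $\C^n$ has this property. Our main result gives a positive answer up to two thirds of the ambient dimension. We denote by $[A]\in H^{2q}(X;\Z)$ the class dual to the cycle of $A$.

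\begin{theorem}\label{th:main}
Let $X$ be a Stein manifold of dimension $n$. Let $A\subset X$ be a closed complex submanifold, or more generally a local complete intersection, of pure dimension
\[
	k\le \tfrac23\, n-1 .
\]
If $[A]$ is a torsion class, then $A$ is the zero set of a holomorphic map $f\colon X\to\C^{n-k}$.
\end{theorem}

For a connected submanifold the condition on $[A]$ is also necessary. Indeed, if $f$ vanishes with multiplicity $m$ along $A$, then $m[A]$ is the Euler class of a trivial bundle. The point of the theorem is that there is no other obstruction. In particular, the Chern classes of the normal bundle play no role.

Recall that $H^i(X;\Z)=0$ for $i>n$, and that a Stein manifold of dimension $k$ embeds properly in $\C^{[3k/2]+2}$ (see \cite[Chapter 9]{Fbook}). This gives the following corollary.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Every closed complex submanifold of $\C^n$ of pure dimension $k\le\frac23n-1$ is the common zero set of $n-k$ entire functions.
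\item In a Stein manifold of dimension $n>1$, every local complete intersection of pure dimension $k<n/2$ is a set-theoretic complete intersection.
\item Every Stein manifold of dimension $k$ is biholomorphic to a set-theoretic complete intersection in $\C^{[3k/2]+2}$.
\end{enumerate}
\end{corollary}

Let us place these statements among the earlier ones. If the equations are required to generate the ideal of $A$, then the normal bundle must be trivial. Forster and Ramspott \cite{FR} proved the converse when $k<n/2$, and when $X=\C^n$ and $k\le\frac23(n-1)$. Forstneri\v c \cite{Fdiv} showed that in part of this range $A$ is even the zero fibre of a submersion. Parts (1) and (2) of Corollary \ref{cor:main} are the set-theoretic counterparts of the two results of Forster and Ramspott, with the hypothesis on the normal bundle removed and with almost the same bounds.

For nontrivial normal bundles the classical tool is Ferrand's doubling construction \cite{Ferrand}, which replaces a line subbundle of the normal bundle by its square. With its help, B\u anic\u a and Forster \cite{BF} obtained Corollary \ref{cor:main}(2) for $k\le 3$; see also Schneider \cite{Schneider}. The results in dimension $k\ge4$ that are known to us all impose conditions on the normal bundle or on its Chern classes. Doubling alters the stable class of the normal bundle only by sums of line bundles. It is therefore of no use for a bundle with $c_2\ne0$ over the affine quadric of dimension four, which has the homotopy type of $S^4$.

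\begin{example}
A closed submanifold of $\C^n$ of pure dimension $k$ is a set-theoretic complete intersection in the following cases: $k=4$, $n\ge 8$; \ $k=5$, $n\ge 9$; \ $k=6$, $n\ge 11$; \ $k=7$, $n\ge 12$.
\end{example}

As in the work of Boraty\'nski \cite{Bor} on the algebraic problem, the essential case is that of the zero section of a vector bundle. With $q=n-k$, the inequality in Theorem \ref{th:main} reads $k\le 2q-3$.

\begin{theorem}\label{th:bundle}
Let $N$ be a holomorphic vector bundle of rank $q\ge2$ on a Stein manifold $U$. Assume that $N$ is topologically induced from a CW complex of dimension at most $2q-3$. Then there is a holomorphic map $F\colon N\to\C^q$, polynomial on the fibres, whose zero set coincides with the zero section in a neighborhood of the latter. The multiplicity of $F$ along the zero section is a constant depending only on $q$.
\end{theorem}

The map $F$ cannot in general be homogeneous, since this would force the Chern classes of $N$ to be torsion. To construct it we blow up the zero section, and then blow up a multisection $Z$ of the exceptional divisor $\PP(N)$. We obtain $Z$ as an abstract branched cover of the base with prescribed characteristic classes, and embed it by general position. The classes are chosen so that a natural line bundle $\Lcal$ on the total exceptional set satisfies $c_1(\Lcal)^q=0$. We then show that this identity is enough to find $q$ sections of powers of $\Lcal$ without common zeros. They are first found continuously over the base, and then made holomorphic by an Oka principle.

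Two questions remain. The bound on $k$ is needed to avoid double points when $Z$ is placed in $\PP(N)$, and we do not know whether Theorem \ref{th:main} holds without it. Also, our equations are transcendental even if $A\subset\C^n$ is algebraic, so the corresponding problem for polynomials is not settled here.

\section{Proof of Theorems \ref{th:main} and \ref{th:bundle}}\label{sec:proofs}

A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighborhood of a compact convex set in $\C^m$ is a uniform limit, on that set, of entire maps $\C^m\to Y$. By Forstneri\v c's theorem \cite[Theorem 5.4.4]{Fbook}, a holomorphic fibre bundle with Oka fibre over a Stein manifold has a holomorphic section whenever it has a continuous one. We shall recognize Oka manifolds as follows.

\begin{theorem}\label{th:local}
Let $Y$ be a complex manifold. Assume that every point $y_0\in Y$ has a neighborhood $U$ and holomorphic maps $s_1,\ldots,s_m\colon U\times\C\to Y$ such that $s_j(y,0)=y$ and the vectors $\partial_t s_j(y_0,0)$ span $T_{y_0}Y$. Then $Y$ is Oka.
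\end{theorem}

Local criteria for the Oka property are the subject of the recent preprint \cite{ADGWX}, and we claim no priority for Theorem \ref{th:local}. A complete proof is given in \S\ref{sec:local}.

We now fix the notation. Let $q\ge3$ and $G=GL_q(\C)\times GL_q(\C)$. Let $N$ and $V$ be the standard representations of the two factors. A principal $G$-bundle on a space $B$ is the same thing as a pair of vector bundles of rank $q$, which we again call $N$ and $V$. For a $G$-variety $S$ we write $S_B\to B$ for the associated bundle with fibre $S$.

For a vector bundle $E$ of rank $e$, let $\pi\colon\PP(E)\to B$ be the bundle of lines, and let $\eta=c_1(\Ocal(1))$. The Segre classes are $s_i(E)=\pi_*(\eta^{e-1+i})$, so that $s(E)=c(E)^{-1}$. The blow-up $\wh N$ of $N$ at the origin is the total space of $\Ocal(-1)$ over $\PP(N)$. Its exceptional divisor $\PP(N)$ is the zero set of the tautological section $u$ of $\Ocal(-1)$. Dividing by $u^r$, we regard a polynomial on $N$ which vanishes to order $r$ at $0$ as a section of $\Ocal(r)$ on $\wh N$.

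For $c\ge2$, a \emph{$c$-tower} is a $G$-variety obtained from a point by finitely many operations of two kinds:
\begin{itemize}
\item passing to the total space of an equivariant algebraic vector bundle;
\item removing an invariant closed subvariety of codimension at least $c$.
\end{itemize}
A $c$-tower is smooth and irreducible. By general position it is $(2c-2)$-connected.

\begin{lemma}\label{lem:cover}
There is an integer $\ell$, depending only on $q$, with the following property. For every $r\ge1$ there are a $(q-1)$-tower $S$ and a smooth invariant closed subvariety $Z\subset S\times\PP(N)$ such that $p\colon Z\to S$ is finite and flat of degree $\ell$, and the following hold in rational $G$-equivariant cohomology:
\begin{enumerate}
\item[\rm (i)] the normal bundle of $Z$ in $S\times\wh N$ has total Chern class $(1+r\eta)^q$;
\item[\rm (ii)] $p_*(\eta^i)=\ell\, s_i(V)$ for all $i\ge0$.
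\end{enumerate}
\end{lemma}

The next two lemmas have the following setting:
\begin{itemize}
\item $S$ is a $2$-tower and $P$ is an equivariant algebraic vector bundle on $S$;
\item $C\subset\PP(P)$ is an invariant closed subvariety whose fibres $C_s$, $s\in S$, have dimension at most $q-1$;
\item for $\bd=(d_1,\ldots,d_q)\in\Z_{>0}^q$, $Y_\bd$ is the set of all $(s,f_1,\ldots,f_q)$ such that the forms $f_i\in\Sym^{d_i}P_s^*$ have no common zero on $C_s$.
\end{itemize}
Thus $Y_\bd$ is an invariant Zariski open subset of a vector bundle over $S$. In particular, it is a connected complex manifold with a holomorphic $G$-action.

\begin{lemma}\label{lem:Oka}
Given $d_1,\ldots,d_{q-1}$, the manifold $Y_\bd$ is Oka for all sufficiently large $d_q$.
\end{lemma}

\begin{lemma}\label{lem:top}
Let $B$ be a finite simplicial complex with a principal $G$-bundle. Assume that $S_B\to B$ has a continuous section, and that for every such section $\sigma$ the class $c_1(\Ocal(1))^q$ vanishes in $H^{2q}(C_\sigma;\Q)$, where $C_\sigma\to B$ is the pullback of $C_B$ by $\sigma$. Then there are $d_1,\ldots,d_{q-1}$ such that $(Y_\bd)_B\to B$ has a continuous section for infinitely many $d_q$.
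\end{lemma}

Lemma \ref{lem:cover} is proved in \S\ref{sec:covers}, and Lemmas \ref{lem:Oka} and \ref{lem:top} in \S\ref{sec:forms}. We also need a standard fact from obstruction theory.

\begin{lemma}\label{lem:powers}
Let $(M,M_0)$ be a finite dimensional CW pair and $L$ a complex line bundle on $M$. Let $g=(g_1,\ldots,g_q)$, $q\ge2$, be a nowhere vanishing section of $L^{\oplus q}$ over $M_0$ whose relative Euler class in $H^{2q}(M,M_0;\Z)$ is torsion. Then for some $a\ge1$ the section $(g_1^a,\ldots,g_q^a)$ extends to a nowhere vanishing section of $(L^a)^{\oplus q}$ over $M$.
\end{lemma}

\begin{proof}
Raising the coordinates to the power $a$ is a self-map of $\C^q\setminus\{0\}\simeq S^{2q-1}$ of degree $a^q$, and it multiplies the Euler class by $a^q$. We may thus assume that this class is zero, so $g$ extends over the $2q$-skeleton. The further obstruction cocycles take values in the finite groups $\pi_i(S^{2q-1})$, $i\ge 2q$. Each of these groups is annihilated by some power map, because the mapping telescope of all power maps is the rationalized sphere. Hence each obstruction disappears after taking a further power, and there are finitely many of them.
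\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bundle}]
If $q=2$ then $N$ is trivial by the Oka--Grauert principle, so let $q\ge3$. The $(2q-3)$-skeleton of $BU(q)$ is homotopy equivalent to a finite simplicial complex $B$ of dimension at most $2q-3$. Our bundle is topologically induced, by a map $U\to B$, from the universal bundle $N$ on $B$. All choices below are made on $B$, so they depend only on $q$.

\smallskip
\noindent\emph{Step 1: the bundle $V$.} Let $\ell$ be as in Lemma \ref{lem:cover}. We claim that there are an integer $r\ge\ell+2q$ and a vector bundle $V$ of rank $q$ on $B$ such that
\begin{equation}\label{eq:Segre}
	\ell\, s_i(V)=-r^q s_i(N)\quad\text{in } H^{2i}(B;\Q),\qquad i\ge1.
\end{equation}
Put $\rho=r^q/\ell$. The Chern character is a universal polynomial in the Segre classes. Hence \eqref{eq:Segre} amounts to an equation $\ch V-q=\sum_{j\ge1}\rho^jx_j$, with finitely many fixed classes $x_j\in\wt H^{\rm even}(B;\Q)$. Since $\ch\colon \wt K(B)\otimes\Q\to \wt H^{\rm even}(B;\Q)$ is an isomorphism, the right hand side lies in $\ch\wt K(B)$ when $r$ is sufficiently divisible. As $\dim B<2q$, every element of $\wt K(B)$ is represented by a bundle of rank $q$. This proves the claim. The pair $(N,V)$ is a principal $G$-bundle on $B$.

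\smallskip
\noindent\emph{Step 2: the linear system.} Let $S$ and $Z$ be given by Lemma \ref{lem:cover} for this $r$. Let $\beta\colon\wt N\to S\times\wh N$ be the blow-up along $Z$, with exceptional divisor $D$, and set
\[
	\Lcal=\beta^*\Ocal(r)\otimes\Ocal(-D),\qquad C=\beta^{-1}(S\times\PP(N)).
\]
The fibre of $\beta$ is a point off $Z$, and a $\PP^{q-1}$ over each point of $Z$. So the fibres of $C\to S$ have dimension $q-1$. For $s\in S$ put
\[
	J_s=\{F_r+F_{r+1}:\ F_i\in\Sym^iN^*,\ F_r|_{Z_s}=0\},
\]
where $Z_s\subset\PP(N)$ is the scheme-theoretic fibre. A finite subscheme of $\PP(N)$ of length at most $r+1$ imposes independent conditions on forms of degree $r$. Hence $J$ is an equivariant vector bundle on $S$. Its elements are sections of $\Ical_s(r)$, where $\Ical_s$ is the ideal of $Z_s$ in $\wh N$, and thus they are sections of $\Lcal$.

For distinct points $x,y\in\PP(N)$ the evaluation map
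\begin{equation}\label{eq:eval}
	J_s\longrightarrow (\Ical_s(r)\otimes\C_x)\oplus(\Ical_s(r)\otimes\C_y)
\end{equation}
is surjective. Indeed, $\Ical_s$ is generated by $u$ and by the ideal $\Ical'_s$ of $Z_s$ in $\PP(N)$, which has $q-1$ local generators. The ideal $\Ical'_s\mathfrak m_x\mathfrak m_y$ has colength at most $\ell+2q\le r$. So the forms $F_r$ yield all elements of the target which come from $\Ical'_s$, and the forms $F_{r+1}$ yield all multiples of $u$.

The fibre of $\beta$ over $(s,x)$ is the space of lines in $(\Ical_s(r)\otimes\C_x)^*$. By \eqref{eq:eval}, $J$ therefore defines an injective proper morphism $C\to\PP(J^*)$ over $S$, which pulls back $\Ocal(1)$ to $\Lcal$. We identify $C$ with its image. We are then in the setting of Lemmas \ref{lem:Oka} and \ref{lem:top}, with $P=J^*$.

\smallskip
\noindent\emph{Step 3: the vanishing of $c_1(\Lcal)^q$.} We compute in rational equivariant cohomology. Let $\nu$ be the normal bundle of $Z$ in $S\times\wh N$, and let $j\colon D\to\wt N$ be the inclusion. The key formula for blow-ups \cite[Proposition 6.7(a)]{Fulton} says that $\beta^*[Z]=j_*c_{q-1}(\beta^*\nu/\Ocal_D(D))$. By Lemma \ref{lem:cover}(i) this gives
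\[
	\beta^*[Z]=D\sum_{i=0}^{q-1}\binom qi(r\eta)^i(-D)^{q-1-i}=(r\eta)^q-(r\eta-D)^q .
\]
Let $\xi$ be the class of $Z$ in $S\times\PP(N)$. The normal bundle of $\PP(N)$ in $\wh N$ is $\Ocal(-1)$, so $[Z]$ restricts to $-\eta\xi$ on $S\times\PP(N)$. Hence on $C$ we have
\[
	c_1(\Lcal)^q=\beta^*\theta,\qquad \theta=r^q\eta^q+\eta\xi .
\]
By Lemma \ref{lem:cover}(ii),
\[
	\pi_*(\theta\eta^i)=r^qs_{i+1}(N)+\ell\,s_{i+1}(V),\qquad i\ge0.
\]

The tower $S$ is $(2q-4)$-connected and $\dim B\le 2q-3$, so $S_B\to B$ has a continuous section. Pull back $\theta$ by any such section $\sigma$ to a class $\theta_\sigma$ on the projective bundle $\PP(N)\to B$. By \eqref{eq:Segre} we have $\pi_*(\theta_\sigma\eta^i)=0$ for all $i\ge0$. The projective bundle theorem now gives $\theta_\sigma=0$. Thus $c_1(\Lcal)^q=0$ in $H^{2q}(C_\sigma;\Q)$.

\smallskip
\noindent\emph{Step 4: conclusion.} By Lemmas \ref{lem:top} and \ref{lem:Oka} there is $\bd$ such that $Y=Y_\bd$ is Oka and $Y_B\to B$ has a continuous section. A point $y=(s,f_1,\ldots,f_q)\in Y$ has $f_i\in\Sym^{d_i}J_s$. Multiplication of polynomials turns it into a polynomial map $F_y\colon N\to\C^q$ with $F_y(0)=0$. The map $(y,z)\mapsto F_y(z)$ is holomorphic and $G$-invariant.

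The $f_i$ also define sections of $\Lcal^{d_i}$ on $Y\times_S\wt N$, which have no common zero on $Y\times_SC$. The projection $Y\times_S\wt N\to Y\times N$ is proper, and $Y\times_SC$ is the preimage of $Y\times\{0\}$. Off this preimage, the sections have the same zeros as the components of $F_y$. It follows that $F_y(z)\ne0$ for all $(y,z)$ with $z\ne0$ in a neighborhood of $Y\times\{0\}$. The multiplicity of $F_y$ at $0$ is then locally constant in $y$, and hence constant.

Finally, pull back $V$ to $U$ and give it a holomorphic structure by the Oka--Grauert principle. Together with the given bundle $N$, this defines a holomorphic fibre bundle $Y_U\to U$ with Oka fibre. It has a continuous section, induced from $B$, and hence a holomorphic section $y$. The map $F(x,z)=F_{y(x)}(z)$, for $x\in U$ and $z\in N_x$, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
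Put $q=n-k$. Then $k\le2q-3$, and in particular $q\ge2$. By Hamm \cite{Hamm}, $A$ has the homotopy type of a CW complex of dimension at most $k$. By triangulability and Siu's theorem \cite{Siu}, $A$ has a Stein open neighborhood $U\subset X$ with a continuous retraction onto $A$. The Oka--Grauert principle gives a holomorphic vector bundle $N$ on $U$ which is topologically induced from $A$, and whose restriction to the reduction $A_{\rm red}$ is the normal bundle of $A$. By Cartan's Theorem B, the isomorphism $N^*|_{A_{\rm red}}\cong\Ical_A\otimes\Ocal_{A_{\rm red}}$ lifts to a homomorphism $N^*\to\Ical_A$ on $U$. This homomorphism is surjective near $A$. In other words, there is a holomorphic section $\sigma$ of $N$ whose zero scheme near $A$ is $A$.

Let $F$ be given by Theorem \ref{th:bundle}, and let $d$ be its multiplicity. Near $A$, the map $F\circ\sigma$ vanishes exactly on $A$, and its zero cycle is $d$ times the cycle of $A$. By Theorem B there is a holomorphic map $g\colon X\to\C^q$ which is congruent to $F\circ\sigma$, near $A$, modulo the square of the ideal generated by $F\circ\sigma$. Then $g$ has the same two properties.

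Choose a closed regular neighborhood $T$ of $A$ with $T\cap g^{-1}(0)=A$. The relative Euler class of $g|_{bT}$ lies in $H^{2q}(X\setminus\mathring T,bT;\Z)\cong H^{2q}(X,A;\Z)$. Its image in $H^{2q}(X;\Z)$ is $-d[A]$, because adding the contribution of $A$ gives the Euler class of the trivial bundle. Since $H^{2q-1}(A;\Z)=0$, the map $H^{2q}(X,A;\Z)\to H^{2q}(X;\Z)$ is injective. Hence the relative Euler class is torsion. By Lemma \ref{lem:powers} there are $a\ge1$ and a continuous map $X\to\C^q$ which has zero set $A$ and agrees on $T$ with $h=(g_1^a,\ldots,g_q^a)$.

We now use the Oka principle of Forster and Ramspott \cite{FR}, in the form given in \cite[Theorem 1.3]{Fci}. Let $h\colon X\to\C^q$ be holomorphic, and let $A$ be a union of connected components of $h^{-1}(0)$. If some continuous map $X\to\C^q$ with zero set $A$ agrees with $h$ near $A$, then some holomorphic map $X\to\C^q$ has zero set $A$. This completes the proof.
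\end{proof}

\section{Proof of Lemma \ref{lem:cover}}\label{sec:covers}

We begin with a dimension count.
\begin{equation}\label{eq:count}
\parbox{0.86\textwidth}{If $C$ is a projective variety of dimension at most $m$, then the $m$-tuples of forms of given degrees $\ge\delta$ which have infinitely many common zeros on $C$ form a subvariety of codimension at least $\delta+1$.}
\end{equation}
Indeed, in such a tuple some form vanishes on a positive dimensional irreducible component of the zero set of the preceding ones. This imposes at least $\delta+1$ independent conditions.

By a \emph{cover} we mean a finite equivariant morphism $p\colon Z\to S$ such that $S$ is a $(q-1)$-tower, $Z$ is smooth of pure dimension $\dim S$, and
\begin{equation}\label{eq:corank}
	\operatorname{codim}_Z\{z\in Z:\dim\ker dp_z\ge b\}\ge b\qquad\text{for all } b.
\end{equation}
A cover is flat, and $\ker dp_z$ is the Zariski tangent space of the fibre at $z$. We attach to it the equivariant class
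\[
	\tau=\ch(TZ)-\ch(p^*TS).
\]

Let $\Fcal$ be an equivariant vector bundle on $Z$. To \emph{adjoin a section of $\Fcal$} is to replace $S$ by the total space $S'$ of the vector bundle $p_*\Fcal$, and $Z$ by $Z\times_SS'$. The result is a cover with the same degree and the same class $\tau$, and it carries a tautological section of $\Fcal$. Over a point $s\in S$ this section ranges over $H^0(Z_s,\Fcal)$. So its values at distinct points of $Z_s$ are independent, and its $1$-jet along $Z_s$ at a point is arbitrary. We use three operations on covers. Pullbacks are suppressed from the notation.

\smallskip
(a) \emph{Embedding a bundle.} Given $E$ of rank $2q$ on $Z$, adjoin a section of $\operatorname{Hom}(E,\Ocal^{3q})$. Remove the parameters for which it fails to be injective at some point of the fibre; they form a set of codimension at least $q+1$. Now $E$ is a subbundle of $\Ocal^{3q}$. The degree and $\tau$ are unchanged.

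\smallskip
(b) \emph{Choosing a line.} Given $E$ of rank $e\ge2$ on $Z$, adjoin a section $h$ of $(\Sym^qE^*)^{\oplus(e-1)}$. Remove the parameters for which $h(z)$ has infinitely many zeros in $\PP(E_z)$ for some point $z$ of the fibre. By \eqref{eq:count} they form a set of codimension at least $q+1$. Replace $Z$ by the zero scheme $Z'\subset\PP(E)$ of $h$. On $Z'$ the bundle $E$ has the line subbundle $\Ocal(-1)$. The degree is multiplied by $q^{e-1}$, and $\tau$ increases by
\[
	\ch\bigl(E\otimes\Ocal(1)\bigr)-1-(e-1)\ch\Ocal(q).
\]

\smallskip
(c) \emph{Extracting a root.} Given a line bundle $M$ on $Z$ and an integer $e\ge2$, adjoin a section $\phi$ of $M^e$. Replace $Z$ by $Z'=\{t\in M:t^e=\phi\}$. The degree is multiplied by $e$, and $\tau$ increases by $\ch M-\ch M^e$. This operation takes the place of Ferrand's doubling.

\smallskip
In (b) and (c) the result is again a cover. Since the adjoined section takes arbitrary values, the projection of $Z'$ to the original $Z$ is a smooth morphism, so $Z'$ is smooth. The kernel dimension of $Z'\to S'$ is at most the sum of those of $Z\to S$ and $Z'\to Z\times_SS'$. In each fibre of $Z'\to Z$, the second summand is $\ge b$ only in codimension $\ge b$. In (b) it is the corank of a square matrix, the derivative of $h(z)$ at a zero, and this matrix is arbitrary. In (c) it equals $1$ on $\{t=0\}$ and $0$ elsewhere. Hence \eqref{eq:corank} is preserved.

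\begin{lemma}\label{lem:adjust}
Let $E$ be an equivariant vector bundle of rank $2q$ on a cover, and fix a sign. By operations {\rm (a)--(c)} one can add $\pm(\ch E-2q)$ to $\tau$, while multiplying the degree by a number that depends only on $q$ and on the sign.
\end{lemma}

\begin{proof}
Put $m=3q$. Apply (a) to $E$. Then apply (b) to $E$, to its quotient by the resulting line, and so on. Do the same with $\Ocal^m/E$. We obtain a complete flag in $\Ocal^m$ which contains $E$. Let $L_1,\ldots,L_m$ be its successive quotients.

Let $R$ be the quotient of $\Z[x_1^{\pm1},\ldots,x_m^{\pm1}]$ by the relations $Q=Q(1,\ldots,1)$, for all symmetric Laurent polynomials $Q$. Let $I\subset R$ be the ideal generated by the elements $x_i-1$. It is nilpotent, since $(x_i-1)^m=0$ in $R$. The assignment $x_i\mapsto\ch L_i$ defines a ring homomorphism on $R$, because $L_1,\ldots,L_m$ are the quotients of a flag in a trivial bundle. Both $\ch E-2q$ and the increment of $\tau$ accumulated so far are images of elements of $I$, and these elements depend only on $q$. In view of (c), it remains to show that the additive monoid $\mathfrak M$ generated by the elements $\mu-\mu^e$, for Laurent monomials $\mu$ and $e\ge2$, is all of $I$.

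The sum of $\mu-\mu^e$ over all permutations of the variables is zero in $R$. Hence $\mathfrak M$ is a group. Let $\psi^e$ be the ring endomorphism of $R$ given by $x_i\mapsto x_i^e$. Then $\mathfrak M$ contains $(1-\psi^e)I$ for every $e\ge2$. On $I^j/I^{j+1}$ the map $1-\psi^e$ is multiplication by $1-e^j$. For fixed $j\ge1$, the integers $1-e^j$ with $e\ge2$ have no common prime factor. Therefore $I^j\subset\mathfrak M+I^{j+1}$ for all $j\ge1$. As $I$ is nilpotent, $\mathfrak M=I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Start with $Z=S=\text{point}$ and apply (b) to $V$. Write $\Lambda$ for the line bundle $\Ocal(1)$ of $\PP(V)$. The resulting cover is the zero scheme of a regular section of $(\Lambda^q)^{\oplus(q-1)}$ on $S\times\PP(V)$. Hence it satisfies
\begin{equation}\label{eq:push}
	p_*\bigl(c_1(\Lambda)^i\bigr)=(\deg p)\,s_i(V),\qquad i\ge0 .
\end{equation}
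This identity persists under (a)--(c), since each operation multiplies both sides by the same degree. At this stage $\tau=\ch(V\otimes\Lambda)-1-(q-1)\ch\Lambda^q$. Apply Lemma \ref{lem:adjust} with the plus sign to $E_+$ and with the minus sign to $E_-$, where
\[
	E_+=(N\otimes\Lambda)\oplus\Lambda^{-1}\oplus(\Lambda^q)^{\oplus(q-1)},\qquad
	E_-=(V\otimes\Lambda)\oplus(\Lambda^r)^{\oplus q}.
\]
We get a cover whose degree $\ell$ is independent of $r$, and for which
\begin{equation}\label{eq:tau}
	\tau=\ch(N\otimes\Lambda)-1+\ch\Lambda^{-1}-q\ch\Lambda^r .
\end{equation}

Next adjoin a section $\iota$ of $N\otimes\Lambda$. Remove the parameters for which $\iota$ does not define a closed embedding of the scheme $Z_s$ in $\PP(N)$. They form an invariant closed set, and they are of three types.
\begin{itemize}
\item The section $\iota$ vanishes at a point of $Z_s$. This happens in codimension $q$.
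\item Two distinct points of $Z_s$ have the same image. This happens in codimension $q-1$.
\item The differential is not injective at a point where the tangent space of $Z_s$ has dimension $b\ge1$. By \eqref{eq:corank}, this is a condition of codimension at least $b$ on $s$. For such $s$ it is a condition of codimension $\max(q-b,0)$ on $\iota$. The total codimension is at least $q$.
\end{itemize}
Thus the new parameter space $S$ is a $(q-1)$-tower. Moreover, $Z$ is embedded in $S\times\PP(N)$, and $\Ocal(1)|_Z=\Lambda$. Condition (ii) is \eqref{eq:push}. The normal bundle of $Z$ in $S\times\wh N$ has Chern character
\[
	\ch(N\otimes\Lambda)-1+\ch\Lambda^{-1}-\tau=q\ch\Lambda^r
\]
by \eqref{eq:tau}. This is condition (i).
\end{proof}

\section{Proof of Lemmas \ref{lem:Oka} and \ref{lem:top}}\label{sec:forms}

\begin{proof}[Proof of Lemma \ref{lem:Oka}]
Let $S'$ be the set of all $(s,f_1,\ldots,f_{q-1})$ such that the forms $f_i$ have finitely many common zeros on $C_s$. By \eqref{eq:count}, $S'$ is a $2$-tower. The common zeros form a scheme $W$ with a finite morphism $\varpi\colon W\to S'$. By Serre's theorem, the restriction map
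\begin{equation}\label{eq:Serre}
	\Hcal:=\Sym^dP^*\longrightarrow\varpi_*\Ocal_W(d)
\end{equation}
is surjective on $S'$ for all large $d$. Fix such a $d=d_q$. If $q$ forms have no common zero on $C_s$, then the first $q-1$ of them have only finitely many. Hence $Y_\bd$ is the set of points of the vector bundle $\Hcal\to S'$ which vanish nowhere on the corresponding fibre of $W$.

For every $2$-tower $S'$ there is a smooth surjective morphism $\Omega\to S'$, where $\Omega=\C^m\setminus\Sigma$ and $\Sigma$ is an algebraic subvariety of codimension at least $2$. This follows by induction along the tower. Indeed, every algebraic vector bundle on the quasi-affine variety $\Omega$ is a quotient of a trivial bundle, and taking preimages under a smooth morphism does not decrease codimension.

Pull back $W$, $\Hcal$ and $Y_\bd$ to $\Omega$, and denote the last pullback by $Y$. The map \eqref{eq:Serre} stays surjective, since $\varpi$ is finite. The hypothesis of Theorem \ref{th:local} descends along the surjective submersion $Y\to Y_\bd$, by means of local sections. So it suffices to verify it for $Y$.

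Choose a nonzero polynomial $\Theta$ which vanishes on $\Sigma$ and is such that $W$ is a topological covering, possibly empty, over $\{\Theta\ne0\}$. Fix $y_0\in Y$ over $\omega_0\in\Omega$. For a generic $v\in\C^m$, the line $\omega_0+\C v$ misses $\Sigma$, and the top degree homogeneous part of $\Theta$ does not vanish at $v$. The vectors in $T_{y_0}Y$ which project to such a $v$ span $T_{y_0}Y$. Let $\xi$ be one of them. We shall construct a holomorphic map $s\colon U\times\C\to Y$ with $s(y,0)=y$ and $\partial_ts(y_0,0)=\xi$. Here $U$ is a coordinate polydisc around $y_0$, which will be shrunk several times.

Write $\omega(y)\in\Omega$ for the projection of $y\in U$. By the choice of $v$ there is $R$ such that $\Theta(\omega(y)+tv)\ne0$ for all $y\in U$ and $|t|\ge R$. After shrinking $U$ we also have $\omega(y)+tv\notin\Sigma$ for $|t|\le R$. Thus
\[
	\gamma\colon U\times\C\to\Omega,\qquad \gamma(y,t)=\omega(y)+tv,
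\]
is well defined. Let $W_\gamma$ be the pullback of $W$ by $\gamma$. It is a Stein space, being finite over $U\times\C$.

We claim that $\Ocal(d)$ is holomorphically trivial on $W_\gamma$ if $U$ is small. The part of $W_\gamma$ over $\{y_0\}\times\C$ is a Stein space of dimension at most one, so $\Ocal(d)$ is trivial there. By compactness, $\Ocal(d)$ is topologically trivial over $U\times\{|t|\le R\}$ when $U$ is small. Over $\{|t|\ge R\}$ the space $W_\gamma$ is a covering, so $W_\gamma$ deformation retracts onto its part over $\{|t|\le R\}$. Hence $c_1(\Ocal(d))=0$ on $W_\gamma$, and the claim follows from the exponential sequence. Let $e$ be a nowhere vanishing holomorphic section of $\Ocal(d)$ on $W_\gamma$.

By Theorem B there is a holomorphic section $f$ of $\gamma^*\Hcal$ over $U\times\C$ which, regarded as a map to the total space of $\Hcal$, satisfies $f(y,0)=y$ and $\partial_tf(y_0,0)=\xi$. The function $f/e$ on $W_\gamma$ has no zeros on the finite fibre over $(y_0,0)$. After shrinking $U$, it therefore has a holomorphic logarithm over a neighborhood of $U\times\{0\}$. By Theorem B there is $\psi\in\Ocal(W_\gamma)$ which is congruent to this logarithm modulo $t^2$. Then $e\exp\psi-f$ is a section of $t^2\Ocal(d)$ on $W_\gamma$. By \eqref{eq:Serre} and Theorem B it is the restriction of $t^2f'$, for a holomorphic section $f'$ of $\gamma^*\Hcal$. The section $f+t^2f'$ restricts to $e\exp\psi$, which has no zeros. So it defines the required map $s\colon U\times\C\to Y$. Theorem \ref{th:local} completes the proof.
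\end{proof}

The next proof passes from continuous sections to polynomial ones. For projective spaces, comparisons of this kind go back to Segal \cite{Segal} and Mostovoy \cite{Mostovoy}. Since we are free to raise the degrees, an interpolation argument suffices.

\begin{proof}[Proof of Lemma \ref{lem:top}]
We work with continuous semialgebraic maps; see \cite{BCR}. We may assume that the bundles $N$ and $V$ on $B$ are semialgebraic. Continuous sections of semialgebraic vector bundles over compact sets can be approximated by semialgebraic ones, using partitions of unity. Applying this at each stage of the tower, we find a semialgebraic section $\sigma$ of $S_B$. Then $C_\sigma$ is a compact semialgebraic set, and in particular it is triangulable. Put $t=\dim B+1$. In this proof dimensions are real.

We shall use the following general position statement. Let $W\subset C_\sigma$ be a compact semialgebraic set whose fibres over $B$ have dimension at most $2m$. Let $g$ be a semialgebraic section of a complex vector bundle of rank $m'\le m$ on $W$. Let $\Gcal$ be a finite dimensional space of such sections, whose values at any $t$ distinct points of one fibre can be prescribed. Then:
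\begin{equation}\label{eq:generic}
\parbox{0.86\textwidth}{for a dense set of $\gamma\in\Gcal$, all fibres of $W\cap\{g+\gamma=0\}$ over $B$ have dimension at most $2(m-m')$.}
\end{equation}
To see this, consider the set of all $(\gamma,x_1,\ldots,x_t)$, where the $x_i$ are distinct zeros of $g+\gamma$ in one fibre of $W$. Its dimension is at most $\dim\Gcal+\dim B+2t(m-m')$. Its fibre over a bad $\gamma$ has dimension at least $t(2(m-m')+1)$. So the bad $\gamma$ form a semialgebraic set of dimension at most $\dim\Gcal+\dim B-t<\dim\Gcal$, which proves \eqref{eq:generic}. A suitable space $\Gcal$ always exists: multiply finitely many generating sections by the polynomials of degree less than $t$ in the real coordinates of $C_\sigma$. For the bundle $\Ocal(d)$ with $d\ge t$, we may instead take the span of finitely many generating sections of $\Sym^dP^*$ over $B$.

By the hypothesis and Lemma \ref{lem:powers} with $M_0=\varnothing$, for some $a\ge1$ there are continuous sections $g_1,\ldots,g_q$ of $\Ocal(a)$ on $C_\sigma$ without common zeros. We may take them semialgebraic. We replace them one at a time by sections $f_i$ of $\Sym^{d_i}P^*$ over $B$. Suppose that $1\le i\le q$, and that semialgebraic $f_1,\ldots,f_{i-1}$ have been found such that
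\begin{itemize}
\item $f_1,\ldots,f_{i-1},g_i,\ldots,g_q$ have no common zero on $C_\sigma$, and
\item the fibres of $W_i=C_\sigma\cap\{f_1=\cdots=f_{i-1}=0\}$ have dimension at most $2(q-i)$.
\end{itemize}
For $i=1$ this is our assumption. The first condition is stable under small perturbations. By \eqref{eq:generic} we may thus perturb $g_{i+1},\ldots,g_q$ so that
\[
	W=W_i\cap\{g_{i+1}=\cdots=g_q=0\}
\]
has finite fibres $W_b$, $b\in B$. Their cardinalities are bounded, since $W$ is semialgebraic. The section $g_i$ has no zeros on $W$.

Let $d_i=ja\ge t$ be any multiple of $a$ which exceeds all these cardinalities. For each $b\in B$ there is a form of degree $d_i$ which agrees with $g_i^j$ on the finite set $W_b$. Extend it to a continuous family of forms $f^b$ near $b$. Since $W$ is compact, we have $\operatorname{Re}(f^b/g_i^j)>0$ on $W_{b'}$ for all $b'$ near $b$. This condition is convex. A partition of unity on $B$ therefore gives a continuous section $f_i$ of $\Sym^{d_i}P^*$ without zeros on $W$, and we may take it semialgebraic. Now $f_1,\ldots,f_i,g_{i+1},\ldots,g_q$ have no common zero. If $i<q$, then by \eqref{eq:generic} a small perturbation of $f_i$ also achieves the dimension bound for $W_{i+1}$. This closes the induction.

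At the last step $d_q$ can be any sufficiently large multiple of $a$, and $(\sigma,f_1,\ldots,f_q)$ is a continuous section of $(Y_\bd)_B$.
\end{proof}

\section{Proof of Theorem \ref{th:local}}\label{sec:local}

Fix a complete distance function on $Y$. Let $\Omega\subset\C^a$ and $D\subset\C^b$ be convex open sets. We call a holomorphic map $F\colon\Omega\times D\to Y$ \emph{extendible in $D$} if the following holds. For all compact convex sets $K\subset\Omega$ and $L\subset D$, and every closed ball $L'\supset L$, the map $F$ is a uniform limit on $K\times L$ of maps holomorphic near $K\times L'$. If $a=0$, we simply say that $F$ is \emph{extendible}.

We recall two standard facts from \cite[\S\S 5.7--5.10]{Fbook}. First, a holomorphic map $F$ from a neighborhood of a compact convex set to $Y$ has a \emph{thickening}. This is a holomorphic map $F(z,y)$, defined for $y$ near $0$ in some Euclidean space, which is submersive in $y$ and satisfies $F(z,0)=F(z)$.

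The second fact is the gluing of sprays. Let $Q\subset\C^n$ be a compact convex set and $\zeta$ a linear function. Let $\alpha,\beta\subset\C$ be compact sets which cover $\zeta(Q)$ and satisfy $\overline{\alpha\setminus\beta}\cap\overline{\beta\setminus\alpha}=\varnothing$. Then $Q_\alpha=Q\cap\zeta^{-1}(\alpha)$ and $Q_\beta=Q\cap\zeta^{-1}(\beta)$ form a Cartan pair. Let $a_j(z,\tau)$ and $b_j(z,\tau)$ be holomorphic maps to $Y$, defined for $\tau$ in a fixed ball around $0$, and for $z$ in fixed neighborhoods of $Q_\alpha$ and $Q_\beta$ respectively. Assume that for $z$ in a fixed neighborhood of $Q_\alpha\cap Q_\beta$ both sequences converge uniformly to the same map, which is submersive in $\tau$. Then for large $j$ there is a holomorphic map from a neighborhood of $Q$ to $Y$ which on $Q_\alpha$ has the form $a_j(z,\tau_j(z))$, where $\tau_j\to0$ uniformly. Indeed, on the overlap we have $a_j=b_j\circ\gamma_j$ with fibre preserving maps $\gamma_j$ tending to the identity, and one applies the splitting lemma to $\gamma_j$.

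The first lemma below is modelled on the use of arcs and bumps in \cite{AF}.

\begin{lemma}\label{lem:slices}
Let $Q$ and $\zeta$ be as above, let $\Delta\subset\zeta(Q)$ be a compact convex set with nonempty interior, and put $K=Q\cap\zeta^{-1}(\Delta)$. Let $F\colon\Omega\to Y$ be a holomorphic submersion on a convex open neighborhood of $K$. Assume that for each $\zeta_0\in b\Delta$, the map $F$ is extendible on a convex neighborhood of $Q\cap\zeta^{-1}(\zeta_0)$. Then $F$ is a uniform limit on $K$ of maps holomorphic near $Q$.
\end{lemma}

\begin{proof}
Divide $b\Delta$ by points $\zeta_i$, $i\in\Z/m\Z$, into short arcs $I_i$ from $\zeta_i$ to $\zeta_{i+1}$. We can arrange that $Q\cap\zeta^{-1}(I_i)$ lies in a convex open set $O_i\subset\Omega$ on which $F$ is extendible. Fix a closed disc $\Delta'$ containing $\zeta(Q)$ in its interior. Let $\Gamma_i$ be the segment from $\zeta_i$ to $b\Delta'$ which points away from a fixed interior point of $\Delta$, and put $\Gamma=\bigcup_i\Gamma_i$. Choose $z_i\in Q\cap\zeta^{-1}(\zeta_i)$.

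Let $\chi\colon\Delta\cup\Gamma\to[0,1]$ be a continuous function which equals $1$ on $\Delta$ and vanishes outside short initial parts of the $\Gamma_i$. Put $b=0$ on $\Delta$ and $b=(1-\chi)z_i$ on $\Gamma_i$. The map $z\mapsto\chi(\zeta(z))z+b(\zeta(z))$ is the identity on $K$. If the initial parts are short enough, then by convexity it sends $Q\cap\zeta^{-1}(\Gamma_i)$ into $O_{i-1}\cap O_i$. Approximate $\chi$ and $b$ by polynomials, using Mergelyan's theorem. We get a polynomial map $\Psi$, as close to the identity on $K$ as we wish, such that
\[
	\Psi\bigl(Q\cap\zeta^{-1}(\Delta\cup\Gamma)\bigr)\subset\Omega,\qquad
	\Psi\bigl(Q\cap\zeta^{-1}(\Gamma_i\cup I_i\cup\Gamma_{i+1})\bigr)\subset O_i .
\]

Let $\alpha$ and $\beta$ be the sets of points of $\Delta'$ at distance $\le2\epsilon$ and $\ge\epsilon$ from $\Delta\cup\Gamma$, respectively. Then $\beta$ is a disjoint union of compact sets $\beta_i$, one in each sector between $\Gamma_i$ and $\Gamma_{i+1}$. For small $\epsilon$ we have $\Psi(Q_\alpha)\subset\Omega$ and $\Psi(Q_\alpha\cap Q_{\beta_i})\subset O_i$. Choose maps $F_{i,j}$, holomorphic on a large ball containing $\Psi(Q)$, which converge to $F$ near $\Psi(Q_\alpha\cap Q_{\beta_i})$. Now glue
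\[
	a_j(z,\tau)=F(\Psi(z)+\tau)\ \text{ on }Q_\alpha,\qquad b_j(z,\tau)=F_{i,j}(\Psi(z)+\tau)\ \text{ on }Q_{\beta_i}.
\]
The resulting maps are holomorphic near $Q$, and they converge to $F\circ\Psi$ on $K$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $F(x,z,w)$ be a holomorphic map $\Omega\times D_1\times D_2\to Y$, where $\Omega$ and $D_1\ni0$ are convex open sets and $D_2\subset\C$ is a disc. Assume that $F$ is extendible in $D_1$, and that $F(x,0,w)$ is submersive in $x$ and extendible in $D_2$. Then $F$ is extendible in $D_1\times D_2$.
\end{lemma}

\begin{proof}
Fix compact convex sets $K\subset\Omega$ and $L_1\subset D_1$, and a closed disc $L_2\subset D_2$. Let $Q=K\times L_1'\times L_2'$, where $L_1'$ is a large ball and $L_2'$ is a large disc. Let $\Gamma$ be a radial segment from $bL_2$ to $bL_2'$. By Mergelyan's theorem there is a polynomial $\phi(w)$, as close to $w$ on $L_2$ as we wish, with $\phi(L_2\cup\Gamma)\subset D_2$. Let $\alpha$ and $\beta$ be the sets of points of $L_2'$ at distance $\le2\epsilon$ and $\ge\epsilon$ from $L_2\cup\Gamma$, respectively. We take $\epsilon$ so small that $\phi(\alpha)\subset D_2$.

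The disjoint union $L_2\cup\beta$ has connected complement. By Runge's theorem there are polynomials $\chi_j(w)$ which converge to $1$ near $L_2$ and to $0$ near $\beta$. By the hypotheses there are maps $F_j\to F$ and $F_j^0\to F(\cdot,0,\cdot)$, defined for $z$ and for $w$, respectively, in balls as large as we please. We choose $F_j$ after $\chi_j$, so that
\[
	a_j=F_j\bigl(x+\tau,\chi_j(w)z,\phi(w)\bigr),\qquad b_j=F_j^0\bigl(x+\tau,\phi(w)\bigr)
\]
are defined on fixed neighborhoods of $Q\cap\{w\in\alpha\}$ and $Q\cap\{w\in\beta\}$, for $\tau$ in a fixed small ball. On the overlap both sequences converge to $F(x+\tau,0,\phi(w))$, which is submersive in $\tau$. Gluing yields maps holomorphic near $Q$ which converge to $F(x,z,\phi(w))$ on $K\times L_1\times L_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
\emph{Step 1: polydiscs.} We prove the following statement by induction on $k$.
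\begin{itemize}
\item[$(\mathrm P_k)$] Let $K\subset\C^k$ be a closed polydisc and $M\ge0$. Every holomorphic map to $Y$ from a neighborhood of $K\times\{0\}$ in $\C^k\times\C^M$ is extendible on some convex neighborhood of $K\times\{0\}$.
\end{itemize}

For $k=0$, let $y_0$ be the image of the origin. Let $s_1,\ldots,s_m$ be as in the theorem, and consider
\[
	\Phi(y,t_1,\ldots,t_m)=s_m(\cdots s_2(s_1(y,t_1),t_2)\cdots,t_m)
\]
for $y$ in a small coordinate ball around $y_0$ and $t$ in a small polydisc. This map is submersive in $y$. When $t_{i+1}=\cdots=t_m=0$, it is entire in $t_i$. By Lemma \ref{lem:cross} and descending induction on $i$, it is extendible in $(t_i,\ldots,t_m)$ for every $i$. So $\Phi(y_0,\cdot)$ is extendible, and it is a submersion at $0$. Near the origin the given map factors as $\Phi(y_0,\phi)$ with $\phi$ holomorphic. Approximating $\phi$ by polynomials proves $(\mathrm P_0)$.

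Assume $(\mathrm P_{k-1})$. Write $K=K'\times\Delta_0$, with both factors centered at $0$. Replace the given map by a thickening $F(x,\zeta,w,y)$, where $x\in K'$, $\zeta\in\Delta_0$ and $w\in\C^M$. Let $\Delta$ be a closed disc slightly larger than $\Delta_0$. By $(\mathrm P_{k-1})$ and the compactness of $\Delta$, there is an open polydisc $\Omega\supset K'\times\{0\}\times\{0\}$ in the variables $(x,w,y)$ with two properties: $F$ is submersive in $y$ near $\overline\Omega\times\Delta$, and $F$ is extendible near $\overline\Omega\times\{\zeta_0\}$ for every $\zeta_0\in\Delta$.

Apply Lemma \ref{lem:slices} with $Q$ the product of $\overline\Omega$ and a large disc. It shows that $F$ is extendible in $\zeta$ on $\Omega\times\mathring\Delta$. The restriction of $F$ to $\{\zeta=0\}$ is extendible in all its variables. Hence Lemma \ref{lem:cross} lets us add the coordinates of $(x,w)$, one at a time, to the group of variables in which $F$ is extendible. The variable $y$ stays among the parameters and provides the required submersivity. Setting $y=0$ gives $(\mathrm P_k)$.

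Apply $(\mathrm P_k)$ repeatedly along an exhaustion of $\C^k$ by polydiscs. It follows that every holomorphic map from a neighborhood of a closed polydisc to $Y$ is a uniform limit, on that polydisc, of entire maps.

\smallskip
\noindent\emph{Step 2: convex sets.} We prove the following statement by induction on $k$.
\begin{itemize}
\item[$(\mathrm Q_k)$] Let $K\subset\C^k$ be a compact convex set and $L$ a closed polydisc of any dimension. Every holomorphic map from a neighborhood of $K\times L$ to $Y$ is a uniform limit on $K\times L$ of entire maps.
\end{itemize}
Applied to slightly larger sets, $(\mathrm Q_k)$ shows that the map is extendible on a convex neighborhood of $K\times L$. The statement $(\mathrm Q_0)$ is Step 1.

Assume $(\mathrm Q_{k-1})$. After enlarging $K$ slightly, we may assume that it has nonempty interior and that there is a chain $K=K_0\subset K_1\subset\cdots\subset K_m$ as follows. The set $K_m$ is a polydisc, and $K_{i-1}=K_i\cap\{\operatorname{Re}\zeta_i\le c_i\}$ for linear functions $\zeta_i$ and constants $c_i\in\R$.

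Let $F$ be holomorphic near $K_{i-1}\times L$. Choose a thickening of $F$ which is a submersion near $K_{i-1}\times L\times L'$, where $L'$ is a small closed polydisc. By $(\mathrm Q_{k-1})$, the thickening is extendible near every slice $\{\zeta_i=\text{const}\}$ of this set. Apply Lemma \ref{lem:slices} with $Q=K_i\times L\times L'$ and $\Delta=\zeta_i(K_{i-1})$, and restrict to $0\in L'$. We see that $F$ is a uniform limit on $K_{i-1}\times L$ of maps holomorphic near $K_i\times L$. After $m$ such steps we reach the polydisc $K_m\times L$, where Step 1 applies. This proves $(\mathrm Q_k)$.

Taking $L$ to be a point, we conclude that $Y$ is Oka.
\end{proof}

\end{document}
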